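\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^{n+1}}
\newcommand{\n}{{\bf n}}
\newcommand{\one}{{\bf 1}}

\title[Hypersurfaces of Prescribed Curvature]{Smooth Hypersurfaces with Prescribed Curvature and Asymptotic Boundary in Hyperbolic Space of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension, a strictly locally convex subsolution is shown to yield a smooth complete hypersurface in $\Hy$ with prescribed Gauss curvature and asymptotic boundary, provided the boundary is $C^{1,\alpha}$ with $\alpha>1-2/n$. For $n\ge3$ this exponent is optimal, and the statement is false for every $\sigma_k$ with $k<n$. For general concave curvature functions, we solve the constant curvature problem with mean convex boundary for all $\sigma\in(0,1)$, as conjectured by Guan and Spruck, and a problem with variable curvature for starshaped boundary.
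\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the asymptotic Plateau problem for hypersurfaces of prescribed curvature. We work in the model
\[ \Hy=\{X=(x,x_{n+1})\in\R^n\times\R \mid x_{n+1}>0\},\qquad ds^2=x_{n+1}^{-2}\sum_{i=1}^{n+1}dx_i^2,\qquad n\ge2, \]
and regard $\R^n=\R^n\times\{0\}$ as part of the boundary at infinity. Let $\Omega\subset\R^n$ be a bounded domain, $\Gamma=\partial\Omega$, and let $\psi\in C^\infty(\Hy)$ be positive. One looks for a complete hypersurface $\Sigma$ whose hyperbolic principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ satisfy
\begin{equation}\label{P}
f(\kappa)=\psi\quad\mbox{on }\Sigma,\qquad \partial\Sigma=\Gamma .
\end{equation}
Throughout, $K\subset\R^n$ is an open symmetric convex cone containing the positive cone $\Gamma_n$, and $f\in C^\infty(K)\cap C^0(\overline K)$ is a symmetric function with
\begin{equation}\label{f}
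\begin{gathered}
f_i=\partial f/\partial\lambda_i>0\ \mbox{ and }\ f>0\ \mbox{ in }K,\qquad f=0\ \mbox{ on }\partial K,\\
f\mbox{ concave and homogeneous of degree one},\qquad f(\one)=1,
\end{gathered}
\end{equation}
where $\one=(1,\dots,1)$. The main examples are $H_k^{1/k}$ and $(H_k/H_l)^{1/(k-l)}$, $l<k$, on the G\r arding cone $\Gamma_k$, where $H_k=\sigma_k/\binom nk$. A hypersurface is \emph{admissible} if $\kappa\in K$, and \emph{strictly locally convex} if $\kappa\in\Gamma_n$. For the vertical graph of a function $u>0$, with upward normal, \eqref{P} reads
\begin{equation}\label{D}
f(\kappa[u])=\psi(x,u)\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\Gamma .
\end{equation}
A \emph{subsolution} is a function $\underline u\in C^2(\Omega)\cap C^0(\overline\Omega)$, positive and admissible in $\Omega$, with $f(\kappa[\underline u])\ge\psi(x,\underline u)$ in $\Omega$ and $\underline u=0$ on $\Gamma$.

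Sui \cite{Sui} proved that for $n=2$, $f=\sigma_2^{1/2}$ and smooth $\Gamma$, a strictly locally convex subsolution gives a smooth solution of \eqref{D}. His proof uses a purely interior curvature estimate, which is false for $\sigma_k$ with $k\ge3$. Sui and Sun obtained locally Lipschitz weak solutions for $\sigma_k$ under further assumptions \cite{SS1}. In \cite{SS2} they obtained smooth solutions in two cases: for $k=n$, if the homogeneous problem has a locally convex $C^2$ solution (they apply this to uniformly convex $\Omega$), and for $k<n$, under the assumptions of \cite{SS1}, if $\Omega$ is a ball.

Our first result extends Sui's theorem to all dimensions with no additional hypothesis.

\begin{thm}\label{T1}
Let $n\ge2$, $f=\sigma_n^{1/n}$, and let $\Gamma$ be of class $C^{1,\alpha}$ with $1-\frac2n<\alpha\le1$. If \eqref{D} has a strictly locally convex subsolution $\underline u$, then it has a strictly locally convex solution $u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$ with $u\ge\underline u$.
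\end{thm}

We turn to general $f$, first with $\psi$ equal to a constant $\sigma\in(0,1)$. The case $K=\Gamma_n$ was settled by Guan, Spruck, Szapiel and Xiao \cite{GSS,GS11,GSX}; another proof is due to Smith \cite{Smith}. For general $K$ and mean convex $\Gamma$, Guan and Spruck \cite{GS10} solved \eqref{D} when $\sigma>\sigma_0\approx0.37$, and stated that they expect the result for all $\sigma\in(0,1)$. The full range has since been reached for particular functions. See Lu \cite{Lu} for $H_{n-1}$, Wang \cite{W1,W2} for $H_k/H_{k-1}$ and $H_2$, Mei--Yan \cite{MY} and Wang \cite{W3} for $H_k$, and Shi--Sui \cite{ShS} for the geometric mean of the $p$-fold sums of the $\kappa_i$. We prove the conjecture for every $f$.

\begin{thm}\label{T2}
Let $f$ satisfy \eqref{f}, let $\Gamma$ be smooth with nonnegative Euclidean mean curvature, and let $\psi\equiv\sigma\in(0,1)$. Then \eqref{D} has exactly one admissible solution $u\in C^2(\Omega)\cap C^0(\overline\Omega)$. Its principal curvatures are bounded, $u\in C^\infty(\Omega)\cap C^1(\overline\Omega)$, $u^2\in C^{1,1}(\overline\Omega)$, and $\sqrt{1+|Du|^2}\le1/\sigma$, with equality on $\Gamma$.
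\end{thm}

For starshaped $\Gamma$ we can drop mean convexity and let $\psi$ vary, with arbitrary smooth values in $(0,1)$ along $\Gamma$. The case of constant mean curvature goes back to \cite{GS00}.

\begin{thm}\label{T3}
Let $f$ satisfy \eqref{f} and let $\Gamma=\{e^{\varphi(z)}z\mid z\in\mathbb S^{n-1}\}$ with $\varphi$ smooth. Let $\psi$ be smooth on $\{x_{n+1}\ge0\}\setminus\{0\}$ with $0<\psi<1$, and suppose that either $\psi$ is constant or $X\cdot D\psi>0$ everywhere. Then \eqref{P} is solved by a smooth complete admissible radial graph over the upper hemisphere.
\end{thm}

The last result shows that Theorem \ref{T1} can be extended neither to a smaller $\alpha$ nor to $\sigma_k$ with $k<n$. It also shows that mean convexity cannot be omitted from Theorem \ref{T2} for any cone other than $\Gamma_n$.

\begin{thm}\label{T4}
In each of the following cases there are $\Omega$ and $\psi$ for which \eqref{D} has a smooth strictly locally convex subsolution, but no admissible solution in $C^2(\Omega)\cap C^0(\overline\Omega)$:
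\begin{enumerate}
\item[(a)] $n\ge3$, $f=\sigma_n^{1/n}$, and $\Gamma$ is of class $C^{1,1-2/n}$;
\item[(b)] $f$ is any function satisfying \eqref{f} with $K\ne\Gamma_n$, $\Omega$ is a round annulus, and $\psi$ is a constant in $(0,1)$.
\end{enumerate}
\end{thm}

The three existence theorems rest on one curvature estimate, Proposition \ref{main}. It adapts the Pogorelov type estimate of Sheng, Urbas and Wang \cite{SUW}. Hyperbolic versions of that estimate appear in \cite{SS2} for $\sigma_k$, and in \cite{Smith} for convex hypersurfaces, where it is used to confine singularities to convex hulls. It applies to the part of $\Sigma$ below a totally geodesic hemisphere disjoint from $\Gamma$, and for $K\ne\Gamma_n$ such parts need not exhaust $\Sigma$. Our observation is that they only have to cover a collar of $\Gamma$. The same computation, with the weight $1/x_{n+1}$, then carries the bound across the compact remainder. A hypersurface which meets $\R^n$ at an acute angle always has such a collar, so no special algebraic property of $f$ is needed. We do not settle the case in which $K\ne\Gamma_n$ and $\psi$ vanishes at infinity, which is the setting of \cite{SS1} for $k<n$.

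Section 2 collects formulae and barriers, and section 3 contains the curvature estimates. Theorems \ref{T1}--\ref{T4} are proved in sections 4--7 respectively.

\section{Vertical graphs and basic formulae}

Let $\Sigma$ be an oriented hypersurface with Euclidean unit normal $\nu$ and Euclidean principal curvatures $\tilde\kappa_i$, and let $u=x_{n+1}|_\Sigma$. The hyperbolic unit normal is $\n=u\nu$, and (see \cite[Section 2]{Sui})
\begin{equation}\label{kappa}
\kappa_i=u\tilde\kappa_i+\nu^{n+1}.
\end{equation}
For a vertical graph, the $\kappa_i$ are the eigenvalues of
\begin{equation}\label{A}
A[u]=\frac1w\big(I+u\,\gamma D^2u\,\gamma\big)=\frac1{2w}\,\gamma D^2(u^2+|x|^2)\gamma ,
\end{equation}
where $w=\sqrt{1+|Du|^2}=1/\nu^{n+1}$ and $\gamma=(I+Du\otimes Du)^{-1/2}$.

We write $\langle\,,\rangle$ and ${\bf D}$ for the metric and connection of $\Hy$, and a dot for the Euclidean product. Let $\nabla$ and $h_{ij}$ be the connection and second fundamental form of $\Sigma$, and let $F(A)=f(\lambda(A))$. The function $F$ is concave and increasing on admissible matrices. On an admissible solution of $f(\kappa)=\psi$ put
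\[ L=F^{ij}\nabla_{ij},\qquad T=\sum f_i,\qquad Q=\sum f_i\kappa_i^2 . \]
Order the curvatures by $\kappa_1\ge\dots\ge\kappa_n$. The following consequences of \eqref{f} are standard (see \cite{GS10}):
\begin{equation}\label{facts}
\sum f_i\kappa_i=\psi\le\frac1n\sum\kappa_i,\qquad T\ge1,\qquad f_1\le\dots\le f_n .
\end{equation}
In particular $|\kappa_i|\le(n-1)\kappa_1$. Moreover $f(\lambda+\mu)\ge f(\lambda)+f(\mu)$ on $\overline K$.

The function $\eta=1/x_{n+1}$ satisfies
\begin{equation}\label{eta}
{\bf D}^2\eta=\eta\,\langle\,,\rangle .
\end{equation}
Applying an inversion, so does $|X-z|^2/x_{n+1}$ for $z\in\R^n$. Hence so does
\[ \eta_B=\frac{R^2-|X-z|^2}{x_{n+1}},\qquad\mbox{where } B=\{|X-z|<R\}\subset\R^{n+1}. \]
Every solution of \eqref{eta} satisfies, on $\Sigma$,
\begin{equation}\label{Leta}
\nabla_{ij}\eta=\eta\,\delta_{ij}+\n(\eta)h_{ij},\qquad L\eta=T\eta+\psi\,\n(\eta).
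\end{equation}

For $\sigma\in(0,1)$ the spherical cap
\[ U_{\sigma,\rho,z}(x)=\sqrt{R^2-|x-z|^2}-\sigma R,\qquad R=\rho/\sqrt{1-\sigma^2},\quad x\in B_\rho(z)\subset\R^n, \]
has $\kappa=\sigma\one$. These are the barriers of \cite{GS10}. Let $d(x)=\operatorname{dist}(x,\Gamma)$.

\begin{lemma}\label{cap}
Let $u\in C^2(\Omega)$ be positive and admissible with $f(\kappa[u])=\sigma\in(0,1)$. Then $u\ge U_{\sigma,\rho,z}$ whenever $B_\rho(z)\subset\Omega$. In particular $u\ge\sqrt{\frac{1-\sigma}{1+\sigma}}\;d$.
\end{lemma}

\begin{proof}
Let $\sigma<\sigma'<1$. The cap $U_{\sigma',s,z}$ lies below $u$ for small $s$. At a first contact as $s$ increases in $(0,\rho)$, we would have $A[u]\ge\sigma'I$, and so $f\ge\sigma'$. Thus there is no contact. Let $s\to\rho$ and $\sigma'\to\sigma$. For the last statement take $z=x$ and $\rho=d(x)$.
\end{proof}

We say that $X\in\Hy$ is \emph{covered} if it lies in an open ball $B\subset\R^{n+1}$, centered on $\R^n$, with $\overline B\cap\Gamma=\emptyset$.

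\begin{lemma}\label{cover}
Let $\Gamma$ be $C^2$, let $\Lambda>0$ and $M=\Lambda^2+2$. If $x\in\Omega$, $d=d(x)$ is small enough, and $0<x_{n+1}\le\Lambda d$, then $X=(x,x_{n+1})$ is covered by a ball $B$ of radius $Md$ such that $\operatorname{dist}(B,\Gamma)\ge d/2$ and $\eta_B(X)\ge d/\Lambda$.
\end{lemma}

\begin{proof}
Let $y\in\Gamma$ be the point nearest to $x$, and $e$ the inner unit normal at $y$. Take the center $z=y+(M+\frac12)d\,e$. For small $d$ we have $d(z)=(M+\frac12)d$. Also $M^2d^2-|X-z|^2\ge(M-\frac14-\Lambda^2)d^2\ge d^2$.
\end{proof}

\section{Curvature estimates}

\begin{prop}\label{main}
Let $E\subset\Hy$ be compact, $Z$ a smooth vector field on $\Hy$, $\eta$ a solution of \eqref{eta}, and $a>0$. Let $\Sigma$ be a smooth admissible hypersurface, possibly with boundary, satisfying $f(\kappa)=\psi$. Let $N$ be an open subset of its interior whose closure in $\Sigma$ is compact and contained in $E$. Suppose that $\eta>0$ and $\langle Z,\n\rangle\ge2a$ on $N$. Then
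\[ \sup_N\eta^\beta\kappa_1\le C\Big(1+\sup_{\partial N}\eta^\beta\kappa_1\Big), \]
where $\beta\ge1$ and $C$ depend only on $n$, $E$, $Z$, $\eta$, $a$, $\|\psi\|_{C^2(E)}$ and $\min_E\psi$. They do not depend on $f$.
\end{prop}

\begin{proof}
Put $\zeta=\langle Z,\n\rangle$ and consider $\eta^\beta\kappa_1/(\zeta-a)$ on $\overline N$. We may assume that its maximum is attained at a point $p\in N$ with $\kappa_1(p)\ge1$. It suffices to bound $\eta\kappa_1$ at $p$.

Choose an orthonormal frame $\tau_i$, parallel along geodesics from $p$, with $h_{ij}(p)=\kappa_i\delta_{ij}$. Then $\beta\ln\eta+\ln h_{11}-\ln(\zeta-a)$ has a local maximum at $p$. Write
\[ A_i=\frac{h_{11i}}{\kappa_1},\qquad B_i=\frac{\zeta_i}{\zeta-a},\qquad E_i=\frac{\eta_i}\eta . \]
At $p$ we have $A_i+\beta E_i=B_i$ and
\begin{equation}\label{max}
0\ge\beta\frac{L\eta}\eta+\frac{\sum f_ih_{11ii}}{\kappa_1}-\frac{L\zeta}{\zeta-a}+\sum f_i\big(B_i^2-A_i^2-\beta E_i^2\big).
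\end{equation}
By \eqref{Leta}, $L\eta/\eta\ge T-C/\eta$.

The Gauss and Codazzi equations give $h_{11ii}=h_{ii11}+(\kappa_1\kappa_i-1)(\kappa_1-\kappa_i)$. Differentiating the equation twice, we get
\[ \sum f_ih_{11ii}=\nabla_{11}\psi-F^{ij,rs}h_{ij1}h_{rs1}+(\kappa_1^2+1)\psi-\kappa_1(T+Q). \]
Here $\nabla_{11}\psi\ge-C\kappa_1$. By the concavity inequality of Andrews and Gerhardt (see \cite[Lemma 2.3]{SUW}),
\[ -\frac{F^{ij,rs}h_{ij1}h_{rs1}}{\kappa_1}\ge\sum G_i,\qquad G_i=2\kappa_1\frac{f_i-f_1}{\kappa_1-\kappa_i}A_i^2\ge0, \]
where we set $G_i=0$ if $\kappa_i=\kappa_1$.

The Weingarten formula gives $\zeta_i=\langle{\bf D}_{\tau_i}Z,\n\rangle-\kappa_i\langle Z,\tau_i\rangle$ and
\[ \nabla_{ii}\zeta=-\kappa_i^2\zeta-\sum_kh_{iik}\langle Z,\tau_k\rangle+O(1+|\kappa_i|). \]
Therefore $B_i^2\le C_1(1+\kappa_i^2)$. Since $\sum_if_ih_{iik}=\psi_k$ and $T\ge1$, also
\[ L\zeta\le-\zeta Q+C\sum f_i(1+|\kappa_i|). \]
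Fix $c>0$, depending on $a$ and $\max_E|Z|$, such that $\zeta/(\zeta-a)\ge1+4c$. By the Cauchy inequality, $-L\zeta/(\zeta-a)\ge(1+3c)Q-CT$. Thus \eqref{max} becomes
\begin{equation}\label{max2}
0\ge\psi\kappa_1-\frac{C\beta}\eta+3cQ+(\beta-C_0)T+\sum R_i,
\end{equation}
where $R_i=G_i+f_i(B_i^2-A_i^2-\beta E_i^2)$ and $C_0$ is independent of $\beta$. Fix $\beta=\max\{6,C_0+c\}$. We estimate $R_i$ in two cases.

\smallskip
Case (i): $f_i\ge5f_1$ and $\kappa_i\ge-\kappa_1/5$. Then $\kappa_i<\kappa_1$ and $G_i\ge\frac43f_iA_i^2$. Also $\beta E_i^2=(B_i-A_i)^2/\beta\le\frac13(A_i^2+B_i^2)$. Hence $R_i\ge0$.

\smallskip
Case (ii): $f_i<5f_1$ or $\kappa_i<-\kappa_1/5$. Since $Q\ge f_1\kappa_1^2$ and $Q\ge f_i\kappa_i^2$, either alternative gives $f_i\le25Q/\kappa_1^2$. With $\theta=c/C_1$ we have $A_i^2\le(1+\theta)B_i^2+(1+\theta^{-1})\beta^2E_i^2$. Hence
\[ R_i\ge-cf_i(1+\kappa_i^2)-\frac{Cf_i}{\eta^2}\ge-cf_i(1+\kappa_i^2)-\frac{CQ}{(\eta\kappa_1)^2}. \]

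Inserting both cases in \eqref{max2}, we obtain
\[ 0\ge\psi\kappa_1-\frac C\eta+\Big(2c-\frac C{(\eta\kappa_1)^2}\Big)Q . \]
This bounds $\eta\kappa_1$ at $p$.
\end{proof}

We now use Proposition \ref{main} twice, first with $\eta=\eta_B$ and then with $\eta=1/x_{n+1}$.

\begin{thm}\label{comp}
Let $\Sigma_j\subset\Hy$ be smooth compact admissible hypersurfaces with boundary, satisfying $f^{(j)}(\kappa)=\psi_j$. Here each $f^{(j)}$ satisfies \eqref{f}, and $\psi_j\to\psi>0$ in $C^2_{\rm loc}(\Hy)$. Suppose the $\Sigma_j$ lie in a bounded subset of $\R^{n+1}$, and let $\Sigma_\infty$ be the set of all accumulation points of sequences $X_j\in\Sigma_j$. Assume that
\begin{enumerate}
\item[(i)] $\max_{\partial\Sigma_j}x_{n+1}\to0$ and $\Sigma_\infty\cap\R^n\subset\Gamma$;
\item[(ii)] there is a smooth vector field $Z$ such that, for each $t>0$, $\langle Z,\n\rangle$ has a positive lower bound on $\Sigma_j\cap\{x_{n+1}\ge t\}$, independent of $j$;
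\item[(iii)] all points of $\Sigma_\infty\cap\Hy$ of sufficiently small height are covered.
\end{enumerate}
Then for each $t>0$ there is $C_t$ such that $|\kappa|\le C_t$ on $\Sigma_j\cap\{x_{n+1}\ge t\}$ for all large $j$.
\end{thm}

\begin{proof}
We may take $t$ small. Let $B$ be a ball centered on $\R^n$ with $\overline B\cap\Gamma=\emptyset$. By (i), for large $j$ the sets $\Sigma_j\cap\overline B$ lie in a fixed compact subset of $\Hy$ and do not meet $\partial\Sigma_j$. Proposition \ref{main} with $N=\Sigma_j\cap B$ and $\eta=\eta_B$ gives $\eta_B^\beta\kappa_1\le C$ on $N$, because $\eta_B=0$ on $\partial N$.

By (iii), the compact set $\Sigma_\infty\cap\{x_{n+1}=t\}$ lies in a finite union of open sets $\{\eta_B>c\}$ with $c>0$. The same union contains $\Sigma_j\cap\{x_{n+1}=t\}$ for large $j$. So $\kappa_1\le C$ on these slices. Now apply Proposition \ref{main} with $N=\Sigma_j\cap\{x_{n+1}>t\}$ and $\eta=1/x_{n+1}$.
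\end{proof}

In the applications, the $\Sigma_j$ are graphs with locally bounded gradients. The sets $\{\lambda\in K\mid f(\lambda)\ge c,\ |\lambda|\le C\}$ are compact in $K$, so the curvature bound makes the equations locally uniformly elliptic. They are concave in the second derivatives. The Evans--Krylov and Schauder estimates \cite[Chapters 6 and 17]{GT} then give a subsequence converging locally smoothly to an admissible solution. The limit is properly embedded in $\Hy$, hence complete. Thus it will be enough to verify (i)--(iii).

\section{Existence of strictly locally convex solutions}

In this section $f=\sigma_n^{1/n}$, and we prove Theorem \ref{T1}. By \eqref{A}, $u$ is strictly locally convex exactly when $V=u^2+|x|^2$ has positive definite Hessian. The equation is
\begin{equation}\label{MA}
\det D^2V=2^n\psi^n\,(1+|Du|^2)^{\frac{n+2}2}.
\end{equation}

We use the following result of Sui \cite[Theorem 1.1]{Sui}, whose proof takes place in $\overline{\Omega_\epsilon}$ and makes no use of $\Gamma$. \emph{Let $\underline u$ be a smooth strictly locally convex subsolution, $\epsilon>0$ a regular value of $\underline u$, and $\Omega_\epsilon=\{\underline u>\epsilon\}$. Then there is a strictly locally convex $u\in C^\infty(\overline{\Omega_\epsilon})$ with $f(\kappa[u])=\psi(x,u)$ and $u\ge\underline u$ in $\Omega_\epsilon$, and $u=\epsilon$ on $\partial\Omega_\epsilon$.}

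Our $\underline u$ is only $C^2$, but it is a strict subsolution for $\psi_j=(1-1/j)\psi$, $j\ge2$. Smooth functions are dense in the strong (Whitney) $C^2$ topology on $\Omega$. So there are smooth strictly locally convex subsolutions $\underline u_j$ for $\psi_j$ with $|\underline u_j-\underline u|\le\underline u/j$. Choose regular values $\epsilon_j\to0$ of $\underline u_j$, and let $u_j$ be the resulting solutions on $\Omega_j=\{\underline u_j>\epsilon_j\}$. Define
\[ V_j=|x|^2+u_j^2-\epsilon_j^2\ \mbox{ in }\Omega_j,\qquad V_j=|x|^2\ \mbox{ in }\R^n\setminus\Omega_j . \]
The function $V_j$ is continuous and locally convex in $\Omega_j$. At every other point it is touched from below by $|x|^2$. Hence it is convex on $\R^n$. Since it equals $|x|^2$ outside $\Omega$, both $V_j$ and $DV_j$ are bounded on $\Omega$ independently of $j$. In particular $|Du_j|\le C/u_j$.

A subsequence of $V_j$ converges uniformly to a convex function $V$. It equals $|x|^2$ outside $\Omega$ and $|x|^2+u^2$ in $\Omega$, where $u\in C^0(\overline\Omega)$, $u\ge\underline u$, and $u=0$ on $\Gamma$. The graphs $\Sigma_j$ of $u_j$ satisfy (i) and (ii) of Theorem \ref{comp}, with $Z=\partial_{n+1}$, and $\Sigma_\infty$ is the graph of $u$. Theorem \ref{T1} therefore follows from the next lemma. Its second case is a strict convexity argument of the kind used by Caffarelli \cite{Caf}.

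\begin{lemma}
For every $x_0\in\Omega$, the point $(x_0,u(x_0))$ is covered.
\end{lemma}

\begin{proof}
Let $\ell$ be a supporting affine function of $V$ at $x_0$, and write $\ell-|x|^2=R^2-|x-z|^2$. This function is positive at $x_0$ and nonpositive outside $\Omega$, so $x_0\in B_R(z)\subset\Omega$. Let $Y=\Gamma\cap\partial B_R(z)$, which may be empty.

\smallskip
Case (i): $x_0\notin\operatorname{conv}Y$. Choose an affine function $m$ with $m(x_0)>0$ and $m<0$ on $Y$. For small $s>0$ we have $\ell+sm<|x|^2$ on $\Gamma$. Write $\ell+sm-|x|^2=R'^2-|x-z'|^2$. This is negative on $\Gamma$ and exceeds $u(x_0)^2$ at $x_0$. So the ball with center $z'$ and radius $R'$ covers $(x_0,u(x_0))$.

\smallskip
Case (ii): $x_0\in\operatorname{conv}Y$. We show that this is impossible. By convexity, $V=\ell$ on $\operatorname{conv}Y$. Write $x_0=t_0y_0+(1-t_0)q$ with $y_0\in Y$, $q\in\operatorname{conv}Y$, $q\neq y_0$ and $0<t_0<1$. The hypersurface $\Gamma$ is tangent to $\partial B_R(z)$ at $y_0$. Hence $q-y_0$ is transversal to $\Gamma$ at $y_0$, and
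\[ (V-\ell)(y)=|y-z|^2-R^2\le C|y-y_0|^{1+\alpha}\qquad\mbox{for }y\in\Gamma\mbox{ near }y_0 . \]
By transversality, $(y,t)\mapsto ty+(1-t)q$ is a $C^1$ diffeomorphism from a neighborhood of $(y_0,t_0)$ in $\Gamma\times\R$ onto a neighborhood of $x_0$. Take Euclidean coordinates $(\xi',\xi_n)$ centered at $x_0$, with the line through $y_0$ and $q$ as $\xi_n$-axis. On this axis $y=y_0$, so $|y-y_0|\le C|\xi'|$. Convexity of $V$ now gives $\delta,C_2>0$ such that
\[ 0\le V-\ell\le C_2|\xi'|^{1+\alpha}\qquad\mbox{for }|\xi'|,|\xi_n|\le\delta . \]
For $0<r<\delta$ put
\[ P=\ell+2C_2r^{1+\alpha}\Big(\frac{|\xi'|^2}{r^2}+\frac{\xi_n^2}{\delta^2}\Big). \]
Then $P-V$ vanishes at $x_0$ and is positive on the boundary of the cylinder $\{|\xi'|\le r,\ |\xi_n|\le\delta\}$. For large $j$, $P-V_j$ therefore has an interior minimum in the cylinder. At that point \eqref{MA} gives
\[ c\le\det D^2V_j\le\det D^2P=Cr^{n\alpha-n+2}, \]
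with $c>0$ and $C$ independent of $r$ and $j$. Since $n\alpha-n+2>0$, this fails for small $r$.
\end{proof}

\section{Constant curvature with mean convex boundary}

We prove Theorem \ref{T2}, starting from \cite[Theorem 1.2]{GS10}. \emph{Let $\Gamma$ be smooth and mean convex, let $\sigma\in(0,1)$, and let $f$ satisfy \eqref{f}. Assume that $\lim_{R\to\infty}f(\lambda+Re_n)\ge1+\varepsilon_0$ uniformly for $\lambda$ near $\one$, for some $\varepsilon_0>0$. Then for all small $\epsilon>0$ there is an admissible $u^\epsilon\in C^\infty(\overline\Omega)$ with}
\[ f(\kappa[u^\epsilon])=\sigma\ \mbox{ \emph{in} }\Omega,\qquad u^\epsilon=\epsilon\ \mbox{ \emph{on} }\Gamma,\qquad \sqrt{1+|Du^\epsilon|^2}\le1/\sigma . \]
The additional assumption on $f$ always holds, because $f(\one+e_n)>1$ and $f$ is continuous and increasing.

\subsection*{Existence}
Let $\Lambda=\sqrt{1-\sigma^2}/\sigma$, so that $|Du^\epsilon|\le\Lambda$. A subsequence of $u^\epsilon$ converges uniformly to a function $u$. By Lemma \ref{cap},
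\begin{equation}\label{two}
\sqrt{\tfrac{1-\sigma}{1+\sigma}}\;d\le u\le\Lambda d\quad\mbox{in }\Omega .
\end{equation}
Thus (i) of Theorem \ref{comp} holds. Condition (ii) holds with $Z=\partial_{n+1}$, since $\langle Z,\n\rangle=\nu^{n+1}/u^\epsilon\ge\sigma/u^\epsilon$. Condition (iii) follows from \eqref{two} and Lemma \ref{cover}. Hence $u$ is a smooth admissible solution of \eqref{D}, and $\nu^{n+1}\ge\sigma$.

\subsection*{Behavior at the boundary}
Let $X=(x,u(x))$ with $d=d(x)$ small, and let $B$ be the ball of Lemma \ref{cover}. Translate its center to the origin and dilate by $1/d$. This is an isometry of $\Hy$, and it preserves $\nu$. By \eqref{two}, the image of $\Sigma\cap\overline B$ lies in a compact subset of $\Hy$ independent of $x$. After the transformation, $\eta_B(X)\ge1/\Lambda$. Proposition \ref{main} therefore bounds $\kappa_1(X)$ independently of $x$.

So $\kappa$ is bounded on $\Sigma$, and $u|D^2u|\le C$ by \eqref{A}. It follows that $D^2(u^2)$ is bounded. Applying Lemma \ref{cap} to interior tangent balls of a fixed radius gives $u\ge\Lambda d-Cd^2$. Hence $|u-\Lambda d|\le Cd^2$ and $|D^2(u-\Lambda d)|\le C/d$ near $\Gamma$. Interpolation gives $|D(u-\Lambda d)|\le Cd^{1/2}$. Thus $u\in C^1(\overline\Omega)$ and $|Du|=\Lambda$ on $\Gamma$.

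\subsection*{Uniqueness}
We first show that $\nu^{n+1}>\sigma$ in $\Omega$, using a function considered in \cite{GS11,GSX}. Let $\eta=1/u$ and $\zeta=\nu^{n+1}/u=-\n(\eta)$. By \eqref{eta}, $\zeta_i=h_{ik}\eta_k$. With \eqref{Leta} and the Codazzi equation this gives
\[ L\eta=T\eta-\sigma\zeta,\qquad L\zeta=\sigma\eta-Q\zeta . \]
Since $Q\ge\sigma^2/T$, $T\ge1$ and $0<\zeta\le\eta$,
\[ L(\zeta-\sigma\eta)\le\sigma^2(1-1/T)\zeta-\sigma(T-1)\eta\le0 . \]
The function $\zeta-\sigma\eta$ is nonnegative, and it is positive where $u$ is maximal. By the strong maximum principle it is positive everywhere.

Now let $u_1,u_2$ be admissible solutions, one of which is $u$. Suppose $u_1-u_2$ has a positive maximum. At that point the normals agree, and \eqref{A} gives
\[ A[u_2]\ge sA[u_1]+(1-s)\nu^{n+1}I,\qquad s=u_2/u_1\in(0,1). \]
By concavity $\sigma\ge s\sigma+(1-s)\nu^{n+1}>\sigma$, a contradiction. Theorem \ref{T2} is proved.

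\section{Radial graphs with starshaped boundary}

We prove Theorem \ref{T3}. On $\mathbb S^n$ let $y=z_{n+1}$ and $S_\epsilon=\{y>\epsilon\}$. In this section $\nabla$ is the connection of $\mathbb S^n$, so that $|\nabla y|^2=1-y^2$ and $\nabla^2y=-yI$. The radial graph $X=e^{v(z)}z$ has outward normal $\nu=(z-\nabla v)/w$, where $w=\sqrt{1+|\nabla v|^2}$. By \eqref{kappa}, its principal curvatures are the eigenvalues of
\[ A[v]=\frac1w\big(y\,\gamma\nabla^2v\,\gamma-(\nabla y\cdot\nabla v)I\big),\qquad\gamma=(I+\nabla v\otimes\nabla v)^{-1/2}. \]
This matrix is unchanged when a constant is added to $v$. Extend $\varphi$ to $\{0\le y\le\frac12\}$ so that it is constant along meridians.

To simplify the boundary estimates we use the standard regularization
\[ f^\epsilon(\lambda)=f\Big((1-\epsilon)\lambda+\frac\epsilon n\big(\textstyle\sum\lambda_i\big)\one\Big),\qquad0<\epsilon<1 . \]
It satisfies \eqref{f} on the preimage of $K$ under the linear map in this formula, and $f^\epsilon_i\ge\frac\epsilon n\sum_jf_j^\epsilon$. Until the last step, admissibility, $F$, $L$, $T$ and $Q$ refer to $f^\epsilon$. For $t\in[0,1]$ let $\psi_t=t\psi+(1-t)/2$, and consider
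\begin{equation}\label{R}
F(A[v])=\psi_t(e^vz)\quad\mbox{in }S_\epsilon,\qquad v=t\varphi\quad\mbox{on }\partial S_\epsilon .
\end{equation}
Let $v$ be a smooth admissible solution. In Steps 1 and 2, $\epsilon$ is small and all constants are independent of $\epsilon$ and $t$.

\subsection*{Step 1: barriers}
At an interior maximum of $v$ we would have $A[v]\le0$. So $v\le\max|\varphi|$. As $\psi$ is nondecreasing along rays, it follows that $\psi_t\le\psi^+$ on the graph, for a constant $\psi^+<1$. A cap $U_{\sigma,1,0}$ with $\psi^+<\sigma<1$ is the radial graph of a function $v_\sigma$, smooth on the closed hemisphere, with $A[v_\sigma]=\sigma I$. Hence $v-v_\sigma$ has no interior minimum. Thus $|v|\le C$, and $\psi_t\ge\psi^->0$ on the graph.

For a function $q(y)$ and $y\le\frac12$, we have
\[ wA[t\varphi+q]=ty\,\gamma\nabla^2\varphi\,\gamma-q'y^2\gamma^2+yq''\,\gamma(\nabla y\otimes\nabla y)\gamma-q'(1-y^2)I . \]
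Take $q^-=-M(y-\epsilon)$ and $q^+=-\tau(y-\epsilon)+M(y-\epsilon)^2$, where $\tau=\psi^-/4$ and $M$ is large. Since $0<\gamma\le I$,
\[ A[t\varphi+q^-]\ge\frac{M(1-y^2)-C}{M+C}\,I,\qquad A[t\varphi+q^+]\le(\tau+2M\epsilon+Cy)\,I, \]
with $C$ independent of $M$. Choose $y_1$ small, then $M$ large, and then $\epsilon<y_1/2$ small. We can arrange that for $\epsilon\le y\le y_1$ the first matrix exceeds $\psi^+I$ and the second is less than $\psi^-I$, and that $q^-\le v-t\varphi\le q^+$ at $y=y_1$. The maximum principle gives
\begin{equation}\label{bar}
-M(y-\epsilon)\le v-t\varphi\le-\tau(y-\epsilon)+M(y-\epsilon)^2\qquad\mbox{for }\epsilon\le y\le y_1 .
\end{equation}
In particular $X\cdot\nu=e^v/w\ge c_1>0$ on the boundary.

\subsection*{Step 2: gradient estimate}
Under a normal variation $\phi\n$, the first variation of $f^\epsilon(\kappa)$ is $L\phi+(Q-T)\phi$. Consequently every Killing field $Y$ satisfies
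\[ J\langle Y,\n\rangle=-Y(\psi_t),\qquad\mbox{where }J=L+Q-T-\n(\psi_t). \]
We apply this to the Killing fields $Y=X-x_0$, $x_0\in\R^n$. By the hypothesis on $\psi$ and Step 1, there is $c_2\in(0,c_1)$ such that $Y(\psi_t)\ge0$ on the graph whenever $|x_0|\le c_2$. For such $x_0$ we also have $\langle Y,\n\rangle\ge0$ on the boundary.

The function $\langle X,\n\rangle$ is a positive supersolution of $J$, so $J$ satisfies the maximum principle. Therefore $\langle Y,\n\rangle\ge0$ everywhere. Writing $\nu=(\nu',\nu^{n+1})$, this says that $c_2|\nu'|\le X\cdot\nu$. It follows that $u|\nu^{n+1}|\le X\cdot\nu+|x||\nu'|\le C\,X\cdot\nu$. Since $|\nu|=1$ and $u\le C$, we conclude that
\begin{equation}\label{grad}
\frac1{yw}=\frac{X\cdot\nu}u=\langle X,\n\rangle\ge c>0 .
\end{equation}

\subsection*{Step 3: solvability of \eqref{R}}
In this step constants may depend on $\epsilon$. For the boundary estimate we use a test function as in \cite[Section 5]{GS10}. Near a boundary point choose coordinates $\xi$ with $S_\epsilon=\{\xi_n>0\}$, and let $\omega=v-t\varphi$. The matrix $A$ is affine in $D^2\omega$, with coefficients smooth in $(\xi,D\omega)$. By \eqref{grad} and the bound $f_i^\epsilon\ge\epsilon T/n$, the matrix $a^{ij}=T^{-1}\partial F/\partial\omega_{ij}$ has eigenvalues between two positive constants. The identity $F^{ij}A_{ij}=\psi_t$ gives $|a^{ij}\omega_{ij}|\le C$. Hence
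\begin{equation}\label{nn}
|D^2\omega|\le C\Big(1+\sum_{l<n}|D\omega_l|\Big).
\end{equation}
Differentiating the equation yields
\[ |a^{ij}\omega_{lij}+b^i\omega_{li}|\le C(1+|D^2\omega|),\qquad\mbox{with }|b|\le C(1+|D^2\omega|). \]
For $k<n$ let $W=\pm\omega_k+\sum_{l<n}\omega_l^2$. By \eqref{nn},
\[ a^{ij}W_{ij}+b^iW_i\ge c|D^2\omega|^2-C,\qquad\mbox{and so}\qquad a^{ij}W_{ij}\ge-C(1+|DW|^2). \]
For large $\lambda$, the bounded function $\widetilde W=e^{\lambda W}-1$ thus satisfies $a^{ij}\widetilde W_{ij}\ge-C$, and it vanishes on $\{\xi_n=0\}$. The usual exterior ball barrier gives $\widetilde W_n\le C$ at the boundary point. Hence $|\omega_{kn}|\le C$ there. Since $\omega_{kl}=0$ on the boundary for $k,l<n$, \eqref{nn} bounds $D^2v$ on $\partial S_\epsilon$.

Proposition \ref{main}, with $Z=X$ and $\eta=1/x_{n+1}$, now bounds $D^2v$ in $\overline{S_\epsilon}$. The global Evans--Krylov and Schauder estimates \cite{Kr,GT} bound all higher derivatives. The linearization of \eqref{R} has zeroth order coefficient $-X\cdot D\psi_t\le0$, so it is invertible. For $t=0$ a solution is $v_{1/2}$ plus a constant. The continuity method gives a smooth admissible solution $v^\epsilon$ for $t=1$.

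\subsection*{Step 4: the limit}
By \eqref{bar} and \eqref{grad}, a subsequence of $v^\epsilon$ converges locally uniformly to a function $v$ with
\[ -My\le v-\varphi\le-\tau y+My^2\qquad\mbox{for }y\le y_1 . \]
Conditions (i) and (ii) of Theorem \ref{comp} hold, with $Z=X$. For small $y$, a point $(x,x_{n+1})$ of the limit graph satisfies $\ln|x|-\varphi(x/|x|)\le-\tau y/2$. So $x\in\Omega$ and $x_{n+1}\le Cy\le C'd(x)$, and Lemma \ref{cover} gives (iii).

Hence the curvatures are locally bounded, uniformly in $\epsilon$. The vectors $(1-\epsilon)\kappa+\frac\epsilon n(\sum\kappa_i)\one$ then stay locally in compact subsets of $K$. The Evans--Krylov and Schauder estimates are therefore uniform as well, and $v$ is a smooth admissible solution of $f(\kappa)=\psi$. Theorem \ref{T3} is proved.

\section{Nonexistence results}

\begin{proof}[Proof of Theorem \ref{T4}(a)]
We use a function of the type introduced by Pogorelov \cite{Po}. Write $x=(x',x_n)$, and put $b=2-2/n\in(1,2)$ and $g(s)=(3-s)^{-(b-1)/2}$. Then $(b-1)gg''>bg'^2$ on $[-2,2]$. For $\delta>0$ let
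\[ V_0=1+\delta|x'|^bg(x_n)\qquad\mbox{in }B_2(0). \]
Where $x'\ne0$, the Hessian of $V_0$ is positive definite and
\[ \det D^2V_0=\delta^nb^{n-1}g^{n-2}\big((b-1)gg''-bg'^2\big)\ge c_0>0 . \]
Fix $\delta$ so small that $\Omega=\{x\in B_2\mid V_0>|x|^2\}$ is a $C^{1,b-1}$ perturbation of the unit ball. Note that $b-1=1-2/n$ and $\pm e_n\in\Gamma$.

Let $\psi=\mu\,x_{n+1}^{(n+2)/n}$ with $\mu>0$ small. In terms of $v=u^2$ and $V=v+|x|^2$, equation \eqref{MA} becomes
\begin{equation}\label{MA2}
\det D^2V=(2\mu)^n\big(v+\tfrac14|Dv|^2\big)^{\frac{n+2}2}.
\end{equation}
Choose $\underline v\in C^\infty(\R^n)$, positive in $\Omega$ and zero elsewhere, with $-I\le D^2\underline v\le I$. Then $D^2(\underline v+|x|^2)\ge I$. So $\sqrt{\underline v}$ is a smooth strictly locally convex subsolution when $\mu$ is small.

Suppose $u$ is a strictly locally convex solution. As in section 4, $V$ extends by $|x|^2$ to a convex function on $\R^n$. So $V$ and $DV$ are bounded on $\Omega$ independently of $\mu$ and $u$. By \eqref{MA2}, $\det D^2V<c_0$ if $\mu$ is small. Hence $V_0-V$ has no interior maximum with $x'\ne0$. It has none with $x'=0$ either, since $V$ is $C^2$ and $b<2$. As $V=V_0$ on $\Gamma$, we get $V\ge V_0\ge1$ in $\Omega$. But $V(\pm e_n)=1$, so $V\equiv1$ on the segment joining these points. This contradicts $D^2V>0$.
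\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(b)]
The argument uses a barrier with a vertical tangent, as in the classical nonexistence theorems for the mean curvature equation \cite[Section 14.4]{GT}. Since $K$ is open and $K\ne\Gamma_n$, it contains a vector with a negative entry. Increasing entries and rescaling, we find $m\in(0,1)$ with $(1,\dots,1,-m)\in K$. Let $\mu=f(1,\dots,1,-m)\in(0,1)$. Take
\[ \psi\equiv\sigma\in(0,\mu/16),\qquad\Omega=\{r<|x|<1\}, \]
with $r$ small. If $\chi$ is a smooth defining function of $\Omega$, positive inside, then $\kappa[\delta\chi]\to\one$ uniformly as $\delta\to0$. So $\delta\chi$ is a strictly locally convex subsolution for small $\delta$.

Suppose $u$ is an admissible solution, and write $s=|x|$. Lemma \ref{cap} gives $u\ge d/2$. Hence $u\ge s/4$ for $2r\le s\le\frac12$. For $r<\rho\le2r$ define a radial function $U_\rho$ on $\mathcal A_\rho=\{\rho\le s\le\frac12\}$ by
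\[ U_\rho'=\tan\theta,\qquad\sin\theta=(\rho/s)^m,\qquad U_\rho(\tfrac12)=\tfrac18 . \]
Its Euclidean principal curvatures are $\frac{\sin\theta}s(1,\dots,1,-m)$, and its oscillation is $O(\rho^m)$. Fix $r$ so small that $U_\rho\ge\frac1{16}$ for all these $\rho$.

We claim that if $u\ge s/16$ on $\mathcal A_\rho$, then $u\ge U_\rho$ on $\mathcal A_\rho$. Otherwise $u-U_\rho$ has a negative minimum. It is not attained at $s=\frac12$, where $u\ge\frac18$. It is not attained at $s=\rho$, where $U_\rho'=+\infty$. At an interior minimum, \eqref{kappa} and the superadditivity of $f$ give
\[ \sigma=f(\kappa[u])\ge\frac{u\sin\theta}s\,\mu+\cos\theta\ge\frac\mu{16}\sin\theta+\cos\theta\ge\frac\mu{16}, \]
a contradiction. This proves the claim.

Consider the set of $\rho\in(r,2r]$ for which $u\ge s/16$ on $\mathcal A_\rho$. It is closed in $(r,2r]$ and contains $2r$. For $\rho$ in this set the claim gives $u\ge\frac1{16}>s/16$ on $\mathcal A_\rho$, so the set is also open. Hence it is all of $(r,2r]$, and $u\ge\frac1{16}$ for $r<s\le\frac12$. This is incompatible with $u=0$ on $\{s=r\}$.
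\end{proof}

\end{document}
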